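\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bC}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\ve}{\varepsilon}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\dZ}[1]{\| #1\|_{\bZ}}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SL}{SL}

\newtheorem{theoremintro}{Theorem}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{corollary}[subsubsection]{Corollary}
\numberwithin{equation}{section}
\title[Arithmeticity from one transvection]{Arithmeticity of discrete subgroups of $\Sp_{2n}(\bR)$ from one transvection}
\author{Claude}
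\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gamma$ be a Zariski dense discrete subgroup of $\Sp_{2n}(\bR)$, $n\geq 2$, that contains a transvection. We prove that either $\Gamma$ is commensurable with a conjugate of $\Sp_{2n}(\bZ)$, or its vanishing cycles are uniformly transverse. Nothing is assumed about the matrix entries, and $\Gamma$ need not be finitely generated. In particular, $\Gamma$ is an arithmetic lattice as soon as it has full limit set, or the transvection lies in a copy of $\bZ^2$. The result applies to Zariski dense symplectic hypergeometric groups of every rank, with arbitrary real parameters.

The proof runs a Euclidean algorithm at random and controls it with the Furstenberg set estimate of Ren and Wang. The relations it produces in $\Gamma$ force a rational structure.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

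Beukers and Heckman \cite{BH} determined the Zariski closures of hypergeometric monodromy groups, and Sarnak \cite{Sarnak} asked which of the groups are arithmetic and which are thin. For symplectic groups there are two main kinds of answer. Arithmeticity is proved by finding suitable unipotent elements, following Singh and Venkataramana \cite{SV,BDNa}. Thinness is proved by ping-pong on cones, following Brav and Thomas \cite{BT}. The integral groups of ranks $4$ and $6$ have been sorted in this way, case by case, see \cite{BDNa,BDNt,RTTW}.

Integrality is not essential on the thin side. Filip and Fougeron \cite{FF} found infinitely many discrete hypergeometric groups $\Gamma_N\subset\Sp_4(\bR)$ over fields of growing degree, and Filip \cite{Filip} found discrete families with continuous parameters. All of these have a limit curve whose points are pairwise transverse for the symplectic form. This suggests a question about discrete groups with real entries: is there anything between the transverse groups and the arithmetic ones?

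We show that there is nothing in between, if transversality is measured at the vanishing cycles. The only feature of hypergeometric groups that we use is the transvection given by the monodromy around $1$.

\subsubsection*{Vanishing cycles}
Let $V$ be a real symplectic space of dimension $2n\geq4$, with an auxiliary Euclidean norm. Up to taking the inverse, every symplectic transvection has the form
\[
T_\delta(v)=v+\ip{v,\delta}\delta .
\]
Let $\Gamma\subset\Sp(V)$ be a Zariski dense subgroup containing $T=T_\delta$. We call the elements of $\Delta:=\pm\Gamma\delta$ \emph{vanishing cycles}. The closure $\Lambda$ of their image in $\bP(V)$ is the \emph{limit set}. It is the smallest nonempty closed invariant subset of $\bP(V)$, because $T^k[v]\to[\delta]$ for $v\notin\delta^\perp$. We say that $\Gamma$ is \emph{uniformly transverse} if there is $c>0$ with
\begin{equation}\label{eq:UT}
|\ip{\delta',\delta}|\geq c\,\|\delta'\wedge\delta\|\qquad\text{for all }\delta'\in\Delta .
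\end{equation}
In that case the hyperplane $\delta'^\perp$ meets $\Lambda$ only at $[\delta']$, for every $\delta'\in\Delta$.

\begin{theoremintro}[Trichotomy]\label{thm:main}
Let $\Gamma\subset\Sp_{2n}(\bR)$, $n\geq2$, be Zariski dense and contain a transvection. Exactly one of the following holds:
\begin{enumerate}
\item $\Gamma$ is dense in $\Sp_{2n}(\bR)$.
\item $\Gamma$ is commensurable with a conjugate of $\Sp_{2n}(\bZ)$.
\item $\Gamma$ is discrete and uniformly transverse.
\end{enumerate}
\end{theoremintro}

\begin{proof}
The Lie algebra of the closure of $\Gamma$ is an ideal, so $\Gamma$ is dense or discrete. By Theorem~\ref{thm:arith}, a discrete group for which \eqref{eq:UT} fails satisfies (2). The cases exclude each other, since $\Lambda=\bP(V)$ in the first two.
\end{proof}

Consider the Zariski dense symplectic hypergeometric groups of a given rank with real parameters. Only finitely many parameters mod $\bZ$ fall under (2). Indeed, in that case the local eigenvalues are roots of unity, and their degree is bounded because the adjoint representation is rational. For all other parameters, Theorem~\ref{thm:main} says that discreteness is equivalent to \eqref{eq:UT}.

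\subsubsection*{Recognizing lattices}
The groups in case (3) are very far from lattices, so rather weak hypotheses imply arithmeticity.

\begin{theoremintro}[Criteria for arithmeticity]\label{thm:criteria}
Let $\Gamma\subset\Sp_{2n}(\bR)$, $n\geq 2$, be discrete, Zariski dense, and contain a transvection $T$. The following are equivalent:
\begin{enumerate}
\item $\Gamma$ is commensurable with a conjugate of $\Sp_{2n}(\bZ)$.
\item $\Lambda=\bP(V)$.
\item $\Lambda$ contains a projective line.
\item The centralizer of $T$ in $\Gamma$ is not virtually cyclic.
\item For no $k\geq1$ is the normal closure of $T^k$ in $\Gamma$ a free group.
\end{enumerate}
\end{theoremintro}

See \S\ref{ssec:criteria}. Condition (3) holds, for instance, when the dominant eigenvalues of one element of $\Gamma$ form a simple complex pair whose argument is an irrational multiple of $\pi$.

\subsubsection*{Cones and limit curves}
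When the limit set is connected, discreteness alone produces a system of cones of the kind seen in \cite{BT,FF}. Recall that $\Gamma_N$ is the hypergeometric group with maximal unipotent monodromy at zero and parameters $\frac{N\pm1}{2N},\frac{N\pm3}{2N}$ at infinity.

\begin{theoremintro}[Positivity and maximality]\label{thm:curves}
\leavevmode
\begin{enumerate}
\item In case (3) of Theorem~\ref{thm:main}, suppose that $\Lambda$ is connected. Then the sign of $\ip{\delta_1,\delta_2}\ip{\delta_2,\delta_3}\ip{\delta_3,\delta_1}$ defines an invariant cyclic order on $\Delta/\pm1$.
\item For $N\geq6$, the group $\Gamma_N$ has finite index in every discrete subgroup of $\Sp_4(\bR)$ that contains it.
\end{enumerate}
\end{theoremintro}

See \S\ref{ssec:curves}. In (1), after a choice of signs, two disjoint arcs of vanishing cycles span cones that pair positively with each other. In (2), note that $\Gamma_N$ is virtually free and has infinite covolume.

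\subsubsection*{On the proof}
Three vanishing cycles determine an affine plane on which their transvections act as shears. A point close to the fixed line of a shear can be slid along this line in small steps until it is close to the fixed line of another shear, and so on. Each change of line may increase the distance by a constant factor, so it is not clear that the process can go on. The core of the paper is Theorem~\ref{thm:returns}, which shows that it goes on forever, with branching, from \emph{every} point close enough to the first line.

If \eqref{eq:UT} fails, we can start from a vanishing cycle. We obtain exponentially many group elements that move it by a linear amount, and discreteness forces two of them to agree on it. The resulting relations survive Galois conjugation, and this shows that $\Gamma$ is defined over $\bQ$.

\subsubsection*{Related work, and limitations}
For subgroups of $\Sp_{2n}(\bZ)$, the closest criterion is that of Singh--Venkataramana \cite{SV}, which we use at the last step. For real groups, Oh \cite{Oh} and Benoist--Miquel \cite{BM} proved Margulis's conjecture that a lattice in a horospherical subgroup forces arithmeticity. In $\Sp_{2n}(\bR)$ such a lattice has Hirsch length at least $2n-1$ and centralizes a transvection group; Theorem~\ref{thm:criteria} needs only a $\bZ^2$ containing a transvection. Other criteria are due to Chatterji--Venkataramana \cite{CV} and Fr\k{a}czyk--Gelander \cite{FG}. Dey and Hurtado \cite{DH} discuss whether a full limit set in higher rank forces a lattice, and give infinitely generated counterexamples. By Theorem~\ref{thm:criteria}, no counterexample in $\Sp_{2n}(\bR)$ contains a transvection.

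Raising the dimension of a random walk by a projection theorem is a method of Bourgain--Furman--Lindenstrauss--Mozes \cite{BFLM}. Our multiscale use of it, and the alternative with nearly periodic points, are modeled on B\'enard--He \cite{BHe} and Lindenstrauss--Mohammadi \cite{LM}. Theorem~\ref{thm:returns} is an analogue of the recurrent compact sets of Moreira--Yoccoz \cite{MY}. The surplus of choices that drives the argument is Beardon's inequality for Fuchsian groups with a parabolic \cite{Beardon}.

We do not prove that a hypergeometric group in case (3) is itself a free product, nor do we give an algorithm that decides the case from the parameters. Orthogonal hypergeometric groups contain no transvections and are not treated.

\section{Shears of the plane}\label{sec:shears}

\paragraph{Outline of section}
In \S\ref{ssec:pingpong} we set up a free group generated by four shears. In \S\ref{ssec:two} we state the recurrence theorem and prove the rationality criterion to which it will be applied.

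\subsection{Ping-pong}\label{ssec:pingpong}

\subsubsection{Setup}\label{sssec:setup}
Consider a real or complex affine plane with an area form, and write $\{f,g\}$ for the Jacobian of two affine functions. A nonconstant affine function $f$ defines an area-preserving \emph{shear} $S_f$ by
\[
g\circ S_f=g+\{g,f\}f\qquad\text{for all affine }g .
\]
A \emph{configuration} consists of affine functions $f_0,\dots,f_3$ with $\{f_i,f_j\}\neq0$ for $i\neq j$, such that the lines $\ell_i=\{f_i=0\}$, $i=1,2,3$, meet $\ell_0$ at three distinct points.

Take a large integer $M$. Set $S_i:=S_{f_i}^M$ and $S:=S_0$, and let $H$ be the group generated by the $S_i$. In the coordinates $x=f_1/\{f_1,f_0\}$ and $y=Mf_0$ we have
\[
S(x,y)=(x+y,y).
\]
The point $\ell_i\cap\ell_0$ is $(p_i,0)$, with $p_i$ independent of $M$.

A reduced word $w=S_{i_r}^{k_r}\cdots S_{i_1}^{k_1}$ has $r$ \emph{syllables}. It is \emph{trimmed} if $r\geq1$ and $i_1,i_r\neq0$. A word $S^lgS^k$, with $k,l\in\bZ$ and $g$ trimmed, has \emph{offset} $k$. Its \emph{type} is the index $i\in\{1,2,3\}$ of the rightmost syllable of $g$. We write $\|w\|$ for the operator norm of the $3\times3$ matrix of $w$ in the coordinates $(x,y)$.

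\begin{lemma}[Basic properties]\label{lem:basic}
The following hold for large $M$.
\begin{enumerate}
\item $H$ is free on the $S_i$. A word $w$ has $O_M(1+\log\|w\|)$ syllables. In the real case, $O_M(X^2)$ elements have norm at most $X$.
\item A nontrivial element is conjugate to a power of some $S_i$, or its linear part has trace at least $3$ in absolute value.
\item If $g$ is trimmed of type $i$, then
\begin{equation}\label{eq:g}
y\circ g=q_g(x-p_g+\beta_gy),\qquad y\circ g^{-1}=-q_g(x-p^*_g+\beta^*_gy),
\end{equation}
where $1/q_g$, $\beta_g$, $\beta_g^*$ and $p_g-p_i$ are $O(1/M)$, $p_g^*=O(1)$, and $\|g\|=O(|q_g|)$.
\item If $\gamma\neq\gamma'$ have type $i$ and the same offset, then $\gamma'^{-1}\gamma$ or its inverse has type $i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a norm on affine functions, independent of $M$. From $f\circ S_i^k=f+Mk\{f,f_i\}f_i$ and induction on $r$ we get a constant $C$ such that, for $j\neq i_r$,
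\[
f_j\circ w=\lambda(f_{i_1}+e),\qquad |\lambda|\geq(M/C)^r,\quad\|e\|\leq C/M .
\]
So in the coordinates $(x,f_0)$ the linear part of $w$ has norm at least a constant times $(M/C)^r$. Hence the linear parts form a discrete free subgroup of $\SL_2$, which gives (1). Applying the bound to powers of a word with $i_1\neq i_r$ gives (2). Taking $j=0$ for $g$ and $g^{-1}$ gives \eqref{eq:g}. The bound on $\|g\|$ follows because $g$ preserves area and sends $(p_g,0)$ to $(p_g^*,0)$.

For (4), write $\gamma=wS^k$ and $\gamma'=w'S^k$, where $w,w'$ end in $S_i^{\pm1}$. After exchanging them, $w$ is not an initial segment of $w'$. Then the last letter of $w$ survives in $S^{-k}w'^{-1}w$.
\end{proof}

\subsection{Recurrence and rationality}\label{ssec:two}

The next theorem is proved in \S\S\ref{sec:walk}--\ref{sec:returns}.

\begin{theorem}[Returns of every type]\label{thm:returns}
Take a real configuration and $M$ large. There are a compact set $\cN\subset\{0<y\leq1\}$ and a finite set $F\subset H$ such that:
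\begin{enumerate}
\item The $H$-orbit of every point with $y\neq0$ and $|y|$ small enough meets $\cN$.
\item For every $z\in\cN$ and $i\in\{1,2,3\}$ there is $\gamma\in F$ of type $i$ with $\gamma z\in\cN$.
\end{enumerate}
\end{theorem}

\begin{proposition}[Rationality]\label{prop:rational}
Suppose that a real configuration has irrational ratio $\varrho=(p_3-p_1)/(p_2-p_1)$. Then for large $M$, no point with $|y|\leq1$ is fixed by elements of all three types.
\end{proposition}

\begin{proof}
Choose a field automorphism $\sigma$ of $\bC$ with $\varrho^\sigma\neq\varrho$. Applying $\sigma$ to the coefficients of the $f_i$ in the coordinates $(x,f_0)$ gives a complex configuration. Take $M$ large for both configurations.

Suppose $(x,y)$ is fixed by $S^{l_i}g_iS^{k_i}$, with $g_i$ trimmed of type $i$, for $i=1,2,3$. By \eqref{eq:g} we have $y=q_{g_i}(x+k_iy-p_{g_i}+\beta_{g_i}y)$, and so
\[
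x+k_iy=p_i+O\big((1+|y|)/M\big).
\]
Since $|y|\leq1$, the $k_i$ are distinct and $\frac{k_3-k_1}{k_2-k_1}=\varrho+O(1/M)$.

The same words fix $(x^\sigma,y^\sigma)$ in the conjugate configuration, so
\[
x^\sigma+k_iy^\sigma=p_i^\sigma+O\big((1+|y^\sigma|)/M\big).
\]
Subtracting two of these and using $|k_2-k_1|\geq1$ gives $y^\sigma=O(1)$. Therefore $\frac{k_3-k_1}{k_2-k_1}=\varrho^\sigma+O(1/M)$. This is a contradiction for large $M$.
\end{proof}

\section{A random walk near a line}\label{sec:walk}

\paragraph{Outline of section}
In \S\ref{ssec:pencil} we construct about $J^{1+\eta}$ elements of $H$ of norm about $J$. In \S\ref{ssec:step} we use them to move most points near $\ell_0$ to many other points that are at least as near.

\subsubsection*{General conventions}
Until the end of \S\ref{sec:returns} we fix a real configuration and a large $M$, on which all constants may depend. The real parameter $J$ tends to infinity, possibly along a sequence. The constants in $\lesssim$ and $\asymp$ do not depend on $J$. We write $\dZ{\cdot}$ for the distance to the nearest integer.

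\subsection{A pencil of lines}\label{ssec:pencil}

\begin{lemma}[The family $\cD$]\label{lem:family}
There is $\eta\in(0,1]$ with the following property, where $h=1+\eta$ and $\kappa=\eta/8$. For each large $J$ there is a set $\cD$ of trimmed elements, partitioned into \emph{blocks}, such that:
\begin{enumerate}
\item[(D1)] Each $g\in\cD$ has $|q_g|\asymp J$ and has $\gtrsim\log J$ syllables.
\item[(D2)] $|p_g-p_{g'}|\gtrsim J^{-2}$ for $g\neq g'$.
\item[(D3)] There are $\asymp J^{\kappa h}$ blocks, each of size $\asymp J^{(1-\kappa)h}$. An interval of length $\rho\geq J^{-2\kappa}$ contains points $p_g$ from only a proportion $O(\rho^{1/2})$ of the blocks.
\item[(D4)] Summing over the pairs with $|p_g^*-p^*_{g'}|\leq J^{-10}$, we have
\[
\sum\min\big(J,\dZ{\beta^*_g-\beta^*_{g'}}^{-1}\big)\lesssim J^{2h}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{A linear semigroup.}
For $j=1,2$ let $X_j=\pm y\circ S_j$, with the sign chosen so that $X_j=e_j(x-p_j)$ on $\ell_0$ with $e_j>0$. The Jacobian of $(X_1,X_2)$ with respect to $(x,y)$ has absolute value $c=|q_{S_1S_2^{-1}}|\geq2$. So $(X_1,X_2)$ are coordinates. The line $\ell_0$ has direction $e=(e_1,e_2)^t$, and it misses the origin because $p_1\neq p_2$.

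In these coordinates $S_1^{-1}SS_1$ and $S_2^{-1}SS_2$ are the lower and upper unipotent matrices with off-diagonal entry $\pm c$. Choose $k_0$ with $\sum_{k\leq k_0}(1+ck)^{-1}>1$, and let $\Sigma\subset H$ be the monoid generated by the \emph{letters}
\[
\begin{pmatrix}1&ck\\0&1\end{pmatrix}\begin{pmatrix}1&0\\ck'&1\end{pmatrix},\qquad1\leq k,k'\leq k_0 .
\]
A letter acts on slopes of columns by $t\mapsto1/(ck+1/(ck'+t))$, and on slopes of rows by the same map with $k,k'$ exchanged. These maps send $[0,\infty]$ into $(0,1/c]$, and they send $[0,1]$ to pairwise disjoint closed intervals.

The letters are positive matrices. Thus $\Sigma$ is free, the entries of $u\neq1$ are $\asymp\|u\|$, we have $\|uu'\|\asymp\|u\|\|u'\|$, and $u$ acts on slopes in $[0,1]$ with derivative $\asymp\|u\|^{-2}$. In particular:
\begin{equation}\label{eq:rows}
\parbox{0.85\textwidth}{if $u\neq u'$ have longest common right factor $v$, then the slopes of their first rows differ by $\asymp\|v\|^{-2}$.}
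\end{equation}
The number $n(J)$ of elements of norm at most $J$ satisfies $n(JJ')\asymp n(J)n(J')$, so $n(J)\asymp J^h$ for some $h$. By \eqref{eq:rows}, $h\leq2$. By the choice of $k_0$, the sum of $\|A\|^{-a}$ over the letters exceeds $1$ for some $a>1$. Then $\sum_{u\in\Sigma}\|u\|^{-a}$ diverges, and so $h>1$.

\emph{The family.}
Let $\cD$ consist of the elements $g=S_1u$ with $u\in\Sigma$ and $J\leq\|u\|\leq C_0J$, for a large constant $C_0$. These words are reduced and trimmed as written. Put two elements in the same block if they have the same shortest right factor of norm at least $J^\kappa$.

We have $y\circ g=\pm X_1\circ u$. If $(a_1,a_2)$ is the first row of $u$, then
\[
|q_g|=a_1e_1+a_2e_2,\qquad p_g=\frac{a_1e_1p_1+a_2e_2p_2}{a_1e_1+a_2e_2}.
\]
This gives (D1). Since $p_g$ is a bi-Lipschitz function of $a_2/a_1$, (D2) follows from \eqref{eq:rows}. The number and size of the blocks follow from $n(J)\asymp J^h$. By \eqref{eq:rows} again, the $u$ for which $p_g$ lies in an interval of length $\rho\in[J^{-2\kappa},1]$ have one of $O(1)$ right factors of norm $\asymp\rho^{-1/2}$. They therefore lie in $\lesssim(J^\kappa\rho^{1/2})^h$ blocks, which proves (D3).

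\emph{Proof of (D4).}
The line $u\ell_0$ has direction $ue$. As $\det u=1$, it meets $\{X_1=0\}$ where $X_2=c_1/|q_g|$, for a constant $c_1\neq0$. Next, $x\circ S_1$ equals $\pm X_2/c$ plus an affine function of $X_1$, and $g\ell_0=S_1u\ell_0$ is the line $x=p_g^*-\beta_g^*y$. So, up to additive constants and fixed signs,
\[
p_g^*=\frac{c_1}{c\,|q_g|},\qquad\beta_g^*=\frac{\operatorname{slope}(ue)}{c}.
\]
Two values of $\beta^*$ differ by at most $1/4$, so $\dZ{\cdot}$ in (D4) is the absolute value.

Write a pair as $u=vw$, $u'=vw'$, with $v$ the longest common left factor. There are $O(J^h)$ pairs in which $w$ or $w'$ has at most one letter, and they contribute $O(J^{h+1})$. For the other pairs, the slopes of $we$ and $w'e$ lie in two of the disjoint intervals. Hence $\|we-w'e\|\gtrsim1$ and $|\beta_g^*-\beta^*_{g'}|\asymp\|v\|^{-2}$.

The condition $|p_g^*-p_{g'}^*|\leq J^{-10}$ says that the first row of $v$, applied to $we-w'e$, is $O(J^{-8})$. By \eqref{eq:rows}, at most one $v$ of norm $O(J)$ satisfies this for given $w,w'$. So the pairs with $\|v\|\asymp B$ contribute $\lesssim(J/B)^{2h}B^2$. Since $h>1$, summing over dyadic $B$ gives (D4).
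\end{proof}

\subsection{One step of the walk}\label{ssec:step}

\subsubsection{Setup}
Put $N=J^{10}$ and $R=J^{11}$. We identify the box
\[
Q_N=[0,1]\times[1/N,2/N]
\]
with a unit square by the coordinates $(x,Y)=(x,Ny)$. Balls, areas and densities in a box refer to these coordinates. Let $Q_N^\circ$ be the concentric square of side $1/2$. Fix a grid of side $\asymp R^{-3}$ on the unit square, and call its squares \emph{cells}. Let $1\leq G\leq J^\kappa$ and $N'=GN$.

\begin{proposition}[Moves]\label{prop:moves}
There is a set of \emph{good} cells of $Q_N$, whose complement has area $O(J^{-\eta/4})$, with the following properties. Each good cell $C$ has a set $\cD(C)\subset\cD$ of size $\asymp J^\eta/G$, containing equally many elements from each block. Each $g\in\cD(C)$ comes with one integer $k=O(N)$ and $\asymp N'$ integers $l=O(N')$, and the \emph{moves} $\gamma=S^lgS^k$ of $C$ satisfy:
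\begin{enumerate}
\item $\gamma C\subset Q^\circ_{N'}$, and $\gamma$ is $O(GR)$-Lipschitz in the box coordinates.
\item $x+ky=p_g+O(1/N)$ on $C$.
\item For each cell $C'$ of $Q_{N'}$, the number of $\gamma$ that are moves of some cell $C$ with $\gamma C\cap C'\neq\emptyset$ is $\lesssim N\,W(C')$. Here the mean of $W^2$ over all cells is $\lesssim(GJ^\eta)^2$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $(x,y)$ be uniformly distributed on a horizontal band of $Q_N$ of fixed relative height. We use two elementary facts. Given $y$, the variable $(x-p)/y$ mod $1$ has density $1+O(1/N)$. For $\theta\neq0$, the variable $\theta/y$ mod $1$ has density $1+O(1/(N|\theta|))$.

\emph{Leaving a cell.}
Put $u_g=(x-p_g)/y+\beta_g$, so that $y\circ gS^k=q_gy(u_g+k)$. Cut $Q_N$ into $100$ equal bands. On each band there is an interval $I_g$, of length $\asymp1/(GJ)$, such that $u_g+k\in I_g$ implies $N'\,y\circ gS^k\in[\frac43,\frac53]$. Say that $g$ \emph{hits} if $u_g\in I_g+\bZ$.

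For $g\neq g'$ we have $u_g-u_{g'}=(p_{g'}-p_g)/y+\text{const}$. By (D2), the pair $(u_g,u_{g'})$ mod $1$ has density $1+O(J^{-8})$. So the number of hits in a block has mean $E\asymp J^{\eta-\kappa h}/G$ and variance $\lesssim E+J^{-8}E^2$. By Chebyshev's inequality, every block has at least half its mean number of hits outside a set of area
\[
\lesssim J^{\kappa h}\big(GJ^{\kappa h-\eta}+J^{-8}\big)\lesssim J^{-\eta/4}.
\]
Call a cell good if it contains a point outside this set, and select $\cD(C)$ among the hits at that point.

Then (2) holds and $k=O(N)$. The image of the point under $gS^k$ has $x=O(1)$ and $y\asymp1/N'$, so $\asymp N'$ values of $l$ bring $x$ into $[\frac13,\frac23]$. In box coordinates $S^k$ and $S^l$ are $O(1)$-Lipschitz, and $g$ is $O(N'J)$-Lipschitz. This gives (1).

\emph{Entering a cell.}
On $Q_{N'}$ put $u_g^*=(x-p_g^*)/y+\beta_g^*$. If $S^lgS^k$ sends a point of $Q_N$ to $z\in C'$, then \eqref{eq:g} gives $|u_g^*(z)-l|\lesssim G/J$. Since $u_g^*$ is $O(N')$-Lipschitz, $|u_g^*-l|\leq AG/J$ on all of $C'$, for a constant $A$. So $g$ and $C'$ determine $l$, while $k$ takes $O(N)$ values.

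Let $E_g$ be the event $\dZ{u_g^*}\leq AG/J$, and let $W(C')$ count the $g$ with $C'\subset E_g$. For a pair $g,g'$, write $p$ and $\beta$ for the differences of the $p^*$ and of the $\beta^*$. If $|p|>1/N$, then $E_g\cap E_{g'}$ has area $\lesssim(G/J)^2$. In every case we claim that its area is
\[
\lesssim(G/J)^2\min(J,\dZ{\beta}^{-1}).
\]
If $\dZ\beta\leq4AG/J$, this follows from the area of $E_g$ alone. Otherwise the intersection is empty unless $N'|p|\gtrsim\dZ\beta$, and then $p/y$ mod $1$ has density $\lesssim\dZ\beta^{-1}$. This proves the claim. Summing over pairs with (D4) bounds the mean of $W^2$ by $O((G/J)^2J^{2h})$, as required.
\end{proof}

\subsubsection{The walk}
A point in a good cell $C$ chooses $g\in\cD(C)$ uniformly, then chooses $l$ uniformly, and applies the move. Each move has probability $\asymp1/(NJ^\eta)$. A point in any other cell is killed.

\begin{lemma}[Most points approach the line]\label{lem:descent}
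For every $m>1$ there is $A=A(m)$ with the following property. Let $\nu=\nu_J$ be measures on $Q_N$ of mass at most $1$ and density at most $J^{o(1)}$. Outside a set of $\nu$-measure $o(1)$, every point is sent into $Q^\circ_{N^m}$ by an element of $H$ of norm at most $N^A$.
\end{lemma}

\begin{proof}
One step kills mass at most $J^{o(1)-\eta/4}$. Moves multiply box area by $G$, so by Proposition~\ref{prop:moves}(3) the new measure has density at most $J^{o(1)}W/(GJ^\eta)$. The cells where $W>ZGJ^\eta$ then carry mass at most $J^{o(1)}/Z$. With a suitable $Z=J^{o(1)}$, we remove mass $o(1)$ and obtain a measure on $Q_{N'}$ of density $J^{o(1)}$.

Now repeat with $N'$ in place of $N$. Each step can multiply $\log N$ by any factor up to $1+\kappa/10$, so a bounded number of steps reaches $N^m$.
\end{proof}

\section{Propagation of dimension}\label{sec:dimension}

\paragraph{Outline of section}
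The orbit of a single point carries only atomic measures, and each step magnifies their irregularities by a factor $R$. In \S\ref{ssec:projections} we record a projection estimate. In \S\ref{ssec:profiles} we use it to show that regularity at coarse scales nonetheless persists, and that separation at very fine scales improves it.

\subsection{Projections}\label{ssec:projections}

Write $|P|_\tau$ for the $\tau$-covering number of a set $P$. It is a \emph{$(\tau,t,K)$-set} if $|P\cap B|_\tau\leq K\rho^t|P|_\tau$ for every ball $B$ of radius $\rho\in[\tau,1]$. A dyadic $\tau$-tube is the union of the lines whose slope and intercept lie in a dyadic $\tau$-square of $[-1,1]\times\bR$. Sets of tubes are identified with sets of such squares.

\begin{theorem}[{Ren--Wang \cite[Thm.~4.1]{RW}}]\label{thm:RW}
Let $s\in(0,1]$, $t\in(0,2]$, $\ve>0$, and $u=\min\{t,\frac{s+t}2,1\}$. There is $\ve'>0$ such that the following holds for small dyadic $\tau$. Let $\cP$ be a $(\tau,t,\tau^{-\ve'})$-set of dyadic $\tau$-squares in $[0,1)^2$. For each $p\in\cP$, let $\cT(p)$ be a $(\tau,s,\tau^{-\ve'})$-set of $\asymp L$ dyadic $\tau$-tubes meeting $p$. Then $\bigcup_p\cT(p)$ has $\gtrsim_\ve\tau^{-u+\ve}L$ elements.
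\end{theorem}

We need a version for measures whose total mass may be very small.

\begin{lemma}[Few heavy strips]\label{lem:strips}
Fix $s\in(0,1]$, $t\in[0,2]$ and $A,\ve>0$, and let $u$ be as above. Let $\Theta\subset[-A,A]$ be a $\tau$-separated $(\tau,s,A)$-set. Let $\mu$ be a measure on the unit square that gives mass at most $K\rho^t$ to balls of radius $\rho\in[\tau,1]$. Put $\pi_\theta(x,Y)=x+\theta Y$, and call $(z,\theta)$ \emph{heavy} if
\[
\mu\{z':|\pi_\theta z'-\pi_\theta z|\leq\tau\}>K\tau^{u-\ve}.
\]
Then the proportion of heavy pairs, for $\mu$ times counting measure, tends to $0$ as $\tau\to0$, uniformly in $\mu$, $K$ and $\Theta$.
\end{lemma}

\begin{proof}
We may assume $K=1$, so that the total mass $|\mu|$ is at most $1$. For $t=0$ no pair is heavy, so let $t>0$.

Add up $\lceil1/|\mu|\rceil$ translates of $\mu$ by independent uniform vectors in $[0,1]^2$. The mass of a dyadic square of side $\rho\in[\tau,1]$ becomes a sum of independent terms bounded by $\rho^t$, with mean at most $2\rho^t$. By Chernoff's inequality, for some choice of the translates all these masses are $O(\rho^t\log(1/\tau))$. Heavy pairs stay heavy. So, at the cost of this logarithm, we may assume $1\leq|\mu|\leq2$.

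Suppose that a fixed proportion $c>0$ of the pairs is heavy. Then the points having at least $c|\Theta|/2$ heavy directions have mass $\gtrsim c$. Among the $\tau$-squares containing such a point, choose a family $\cP$ with comparable masses and total mass $\gtrsim c/\log(1/\tau)$. It is a $(\tau,t,O_c(\log^2\tau))$-set. In each square of $\cP$, take such a point and the tubes through it in $\lceil c|\Theta|/2\rceil$ heavy directions.

After a fixed linear change of coordinates, Theorem~\ref{thm:RW} gives $\gtrsim\tau^{-u+\ve/2}|\Theta|$ distinct tubes. But there are only $O(\tau^{-u+\ve})$ in each direction, by the definition of heavy. This is impossible for small $\tau$.
\end{proof}

\subsection{Profiles}\label{ssec:profiles}

\subsubsection{Setup}
From now on $G=1$, so the walk stays in $Q_N$. Let $\mu=\mu_J$ be measures on $Q_N$ of mass at most $1$. We say that $\mu$ has \emph{exponent $b$ at scale $r$} if, for each $\ve>0$, one can remove mass $o(1)$ so that all balls of radius $R^{-r}$ have mass at most $R^{-b+\ve}$.

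We say that $\mu$ has \emph{profile} $\varphi$ if it has exponent $\varphi(r)$ at each scale $r\geq0$. It is \emph{flat up to $r$} if it has exponent $2r$ at scale $r$. It is then flat up to every smaller $r$.

\subsubsection{The directions of a cell}\label{sssec:directions}
Let $(x_0,Y_0)$ be a point of a good cell $C$. By Proposition~\ref{prop:moves}(2), a move $\gamma=S^lgS^k$ of $C$ satisfies
\[
Y\circ\gamma=Nq_g(x+\theta Y-p_g),\qquad\theta=\frac{k+\beta_g}N=\frac{p_g-x_0}{Y_0}+O(1/N).
\]
Also, $\gamma$ is $O(R)$-Lipschitz and preserves area. So if $B$ is a ball of radius $R^{-r}$, then $\gamma^{-1}B$ has diameter $O(R^{1-r})$, and $\pi_\theta$ varies by $O(R^{-1-r})$ on it.

Put $\tau=R^{-2}$ and $s=\kappa/22$, so that $\tau^s=J^{-\kappa}$. By (D2), the values of $\theta$ for $g\in\cD(C)$ are $\tau$-separated. By (D3), an interval of length $\rho\in[\tau,1]$ contains a proportion $\lesssim\max(\rho^{1/2},J^{-\kappa})\leq\rho^s$ of them. So they form a $(\tau,s,O(1))$-set.

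\begin{proposition}[One step]\label{prop:profile}
Let $\mu$ be flat up to $5$, and let $\mu'$ be its image under one step. The mass killed is $o(1)$, and $\mu'$ is flat up to $4$. If $\mu$ also has a concave profile $\varphi$ with slopes in $[0,2]$, then at each scale $r\geq4$ the measure $\mu'$ has exponent
\[
\Phi\varphi(r):=\min\Big\{\varphi(r+1),\ \varphi(r-1)+2,\ \tfrac12\big(\varphi(r-1)+\varphi(r+1)\big)+s\Big\}.
\]
\end{proposition}

\begin{proof}
The cells that are not good have area $O(J^{-\eta/4})$. Since $\mu$ is flat up to $3$, they have mass $o(1)$.

Fix $r\geq4$ and $\ve>0$, and put $t=\frac12(\varphi(r+1)-\varphi(r-1))$. Use the profile at finitely many scales in $[r-1,r+1]$, together with concavity. After removing mass $o(1)$, balls of radius $\rho R^{1-r}$ have mass at most $R^{-\varphi(r-1)+\ve}\rho^t$ for all $\rho\in[\tau,1]$.

Cut each good cell into squares of side $\asymp R^{1-r}$. Apply Lemma~\ref{lem:strips} to each rescaled square, with the directions of \S\ref{sssec:directions}, and discard the heavy pairs. This costs mass $o(1)$. Note that $\varphi(r-1)+2u=\Phi\varphi(r)$.

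Let $B$ be a ball of radius $R^{-r}$ and $\gamma$ a move. The set $\gamma^{-1}B$ meets $O(1)$ of the squares, and in each it is covered by $O(1)$ strips in the direction of $\gamma$. So the remaining points that $\gamma$ can send into $B$ have mass $\lesssim R^{-\Phi\varphi(r)+3\ve}$. They choose $\gamma$ with probability $\lesssim1/(NJ^\eta)$. By Proposition~\ref{prop:moves}(3), the remaining part $\mu''$ of $\mu'$ satisfies, for each cell $C'$,
\begin{equation}\label{eq:ball}
\mu''(B\cap C')\lesssim R^{-\Phi\varphi(r)+3\ve}\,W(C')/J^\eta .
\end{equation}

It remains to discard the cells with $W>R^\ve J^\eta$. Apply \eqref{eq:ball} with the profile $\min(2r,10)$, at scale $4$, and with $\ve/10$ in place of $\ve$. Up to mass $o(1)$, each cell has $\mu'$-mass $\lesssim R^{3\ve/10}W/J^\eta$ times its area. By the bound on the mean of $W^2$, the cells in question have mass $O(R^{-7\ve/10})+o(1)$. So $\mu'$ has exponent $\Phi\varphi(r)$ at scale $r$. The same special profile shows that $\mu'$ is flat up to $4$.
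\end{proof}

Put $a=1/s$ and $m_0=a+5$.

\begin{corollary}[Persistence and improvement]\label{cor:wave}
Let $\mu_0$ be flat up to $m_0$. Let $\mu_j$ be its image after $j$ steps, where an additional mass $o(1)$ may be removed at each step.
\begin{enumerate}
\item For each fixed $j$, the mass lost by time $j$ is $o(1)$.
\item Suppose that $\mu_{j_1}$ has exponent $b>2a$ at some scale $r_*$. Then $\mu_{j_2}$ is flat up to $b/2-a$, for some $j_2\geq j_1$ depending only on $j_1,b,r_*$.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $\psi$ be concave on $\bR$ with slopes in $[0,2]$, and let $\bar\psi(r)$ be its average over $[r-a,r+a]$. Then $\bar\psi\leq\psi$ and $-s\leq\bar\psi''\leq0$. Hence $\frac12(\bar\psi(r-1)+\bar\psi(r+1))\geq\bar\psi(r)-s/2$. It follows that if
\begin{equation}\label{eq:barrier}
\psi_+(r)\leq\min\{\psi(r+1),\ \psi(r-1)+2,\ \psi(r)+s/2\}\quad\text{for all }r,
\end{equation}
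then $\bar\psi_+\leq\Phi\bar\psi$.

First take $\psi_+=\psi=\min(2r,2m_0)$, for which $\bar\psi(r)=2r$ when $r\leq5$. By induction and Proposition~\ref{prop:profile}, every $\mu_j$ has profile $\bar\psi$ and so is flat up to $5$. This proves (1).

For (2), take $\psi_j(r)=\min\{2r,\ r-r_*+js/2,\ b\}$. Consecutive functions satisfy \eqref{eq:barrier}. The measure $\mu_{j_1}$ has profile $\psi_0$, because $\psi_0\leq0$ for $r\leq r_*$ and $\psi_0\leq b$ everywhere. By induction $\mu_{j_1+j}$ has profile $\bar\psi_j$; the scales below $4$ are covered by flatness. For large $j$ we have $\bar\psi_j(b/2-a)=b-2a$.
\end{proof}

\section{Returns from every point}\label{sec:returns}

\paragraph{Outline of section}
In \S\ref{ssec:alternative} we start the walk from a single point very close to $\ell_0$. Either the walk recovers the initial distance to $\ell_0$, or the point is nearly periodic. Both outcomes give a return, and Theorem~\ref{thm:returns} follows in \S\ref{ssec:proofreturns}.

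\subsection{Starting from one point}\label{ssec:alternative}

\begin{lemma}[The initial measure]\label{lem:seed}
There is $m_1>1$ with the following property, where $N_1=N^{m_1}$. Let $z=z_J\in Q_{N_1}$ and $i\in\{1,2,3\}$. There is a probability measure on elements of type $i$, with a common offset and norm $N^{O(1)}$, whose image under $\gamma\mapsto\gamma z$ lies in $Q_N$ and is flat up to $m_0$.
\end{lemma}

\begin{proof}
Cut $Q_N$ into squares of side $\asymp R^{-m_0}$, and apply Lemma~\ref{lem:descent} to Lebesgue measure with $m=3m_0$. All but a proportion $o(1)$ of the squares contain a point where $|y\circ\alpha|\leq2N^{-3m_0}$, for some $\alpha=gS^k$ with $g$ trimmed and $\|\alpha^{\pm1}\|\leq N^{A}$. Here $A$ depends only on $m_0$. By \eqref{eq:g}, there is a point $w$ with $\alpha w=(p_g^*,0)$ at horizontal distance at most $N^{-3m_0}$ from the square.

Choose $k_0$ so that $S^{k_0}z$ is at distance $\asymp1/N_1$ from $\ell_i$. For one choice of sign, $z'=S_i^{\pm1}S^{k_0}z$ has $|y(z')|\asymp1/N_1$. Choose $n\neq0$ so that $S^nz'$ is within $O(1/N_1)$ of $\alpha w$. The word
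\[
\gamma=S^{-k}g^{-1}S^nS_i^{\pm1}S^{k_0}
\]
has type $i$ and offset $k_0$. If $m_1$ is large in terms of $A$ and $m_0$, then $\gamma z$ is within $R^{-m_0}$ of the square, in box coordinates. Omit the squares next to the boundary, and give equal weight to the elements attached to the others.
\end{proof}

\begin{proposition}[Recovery or near periodicity]\label{prop:alternative}
There is $A_1\geq1$ such that for every $D>0$ there is $A_2$ with the following property. For large $J$, every $z\in Q_{N_1}$ and every $i$, some $\gamma$ of type $i$ satisfies one of:
\begin{enumerate}
\item[(A)] $\|\gamma\|\leq N^{A_2}$, and $\gamma z\in[0,1]\times[1.2/N_1,1.8/N_1]$.
\item[(B)] $\|\gamma\|\leq N^{A_1}$, and $|\gamma z-z|\leq N^{-D}$ in the coordinates $(x,y)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix an integer $j_1$, large in terms of $m_1$. Run the walk from the measure of Lemma~\ref{lem:seed}, and keep track of the element of $H$ applied to $z$.

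\emph{Different choices give different words.}
Write the current element as $S^l\gamma_0$, where the leftmost syllable of $\gamma_0$ is not a power of $S$. A move turns it into $S^{l'}gS^{k+l}\gamma_0$. By Proposition~\ref{prop:moves}(2), the point $S^{k+l}\gamma_0z$ has first coordinate $p_g+O(1/N)$. So by (D2), $\gamma_0$ and $k+l$ determine $g$.

In particular at most one $g$ has $k+l=0$. We kill the walk in that case, losing mass $O(J^{-\eta})$. All words then remain reduced, of type $i$, with the same offset. Given the initial element, the word at time $j_1$ determines the successive $g$, reading from the right. So each element of $H$ occurs at time $j_1$ with probability $O(J^{-\eta j_1})$.

Choose $A_1$ so that $\|\gamma'^{-1}\|$ and $\|\gamma'^{-1}\gamma\|$ are at most $N^{A_1}$ for all $\gamma,\gamma'$ occurring at time $j_1$. It does not depend on $D$. We show that along any sequence of $(J,z,i)$ for which (B) fails, (A) eventually holds.

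\emph{Separation.}
Suppose that $\gamma\neq\gamma'$ occur at time $j_1$ and $|\gamma z-\gamma'z|\leq N^{-D-A_1}$. Then $\gamma'^{-1}\gamma$ and its inverse move $z$ by at most $N^{-D}$, and one of them has type $i$ by Lemma~\ref{lem:basic}(4). This would give (B). So the points are separated, and $\mu_{j_1}$ has exponent $b=\eta j_1/11$ at scale $r_*=D+A_1+1$.

\emph{Recovery.}
By Corollary~\ref{cor:wave}, at some time $j_2=j_2(D)$ the measure has mass $1-o(1)$ and is flat up to $m'=b/2-a$. Spread it uniformly over the squares of a grid of side $\asymp R^{-m'}$. After removing mass $o(1)$, the result has density $J^{o(1)}$.

By Lemma~\ref{lem:descent}, some point $\gamma z$ of the walk is within $O(R^{-m'})$ of a point that is sent into $Q^\circ_{N_1}$ by an element $\alpha$ with $\|\alpha\|\leq N^{A(m_1)}$. Since $j_1$, and hence $m'$, is large in terms of $m_1$, the point $\alpha\gamma z$ lies in the rectangle of (A). Finally, $\alpha$ has $O_{m_1}(\log J)$ syllables, while $\gamma$ has $\gtrsim j_1\log J$ by (D1). So $\alpha\gamma$ still has type $i$. Its norm is bounded by a power of $N$ depending only on $j_2$.
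\end{proof}

\subsection{Proof of Theorem~\ref{thm:returns}}\label{ssec:proofreturns}

Take $D=4A_1+m_1+1$ and fix a large $J$. There are $O(N^{2A_1})$ elements of norm at most $N^{A_1}$, and those with $|\operatorname{trace}|\geq3$ have one fixed point each. Choose
\[
y_-\in[1/N_1,1.1/N_1],\qquad y_+\in[1.9/N_1,2/N_1]
\]
at distance at least $N^{-3A_1}/N_1$ from the heights of all these fixed points. Set $\cN=[0,1]\times[y_-,y_+]$.

For (1), take a point with $y\neq0$ very small. A power of $S$ brings it to distance $\asymp|y|$ from $\ell_1$. Powers of $S_1$ then change its height in steps $\asymp|y|$, so one of them brings the height into $[y_-,y_+]$. A last power of $S$ brings it into $\cN$.

For (2), let $z\in\cN$ and take $\gamma$ from Proposition~\ref{prop:alternative}. It suffices to keep the height in $[y_-,y_+]$. Indeed, a bounded power of $S$ on the left then corrects $x$ without changing the type. In case (A) there is nothing to do.

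In case (B), suppose first that the trace is at least $3$ in absolute value. Then $z$ and $\gamma z$ are within $O(N^{A_1-D})$ of the fixed point of $\gamma$. So they lie on the same side of each line $y=y_\pm$.

Otherwise $\gamma$ is conjugate to a power of a generator, by Lemma~\ref{lem:basic}(2). The reduced word of $\gamma^{-1}$ then differs only in the sign of the middle exponent, so it also has type $i$. As $\gamma$ is a shear, $\gamma^{-1}z-z=-(\gamma z-z)$. So one of $\gamma^{\pm1}z$ has height in $[y_-,y_+]$.

The elements used have bounded norm, so they form a finite set $F$. \qed

\section{Arithmeticity}\label{sec:arith}

\paragraph{Outline of section}
In \S\ref{ssec:stabilizers} we apply Theorem~\ref{thm:returns} to a vanishing cycle and find elements that fix it. In \S\ref{ssec:lattice} we deduce first a rational structure, and then a pair of orthogonal vanishing cycles.

\subsection{Stabilizers of vanishing cycles}\label{ssec:stabilizers}

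\subsubsection{Setup}
Throughout this section $\Gamma\subset\Sp(V)$ is discrete, Zariski dense, contains $T_\delta$, and violates \eqref{eq:UT}. Note that $\Delta$ is Zariski dense in $V$.

There are $v_j\in\Delta$ with $\ip{v_j,\delta}\neq0$ and $\ip{v_j,\delta}/\|v_j\wedge\delta\|\to0$. This is immediate unless some $v\in\Delta\setminus\bR\delta$ is orthogonal to $\delta$. In that case take $v_j=T_v^j\delta'$, with $\delta'\in\Delta$ orthogonal to neither $v$ nor $\delta$. Passing to a subsequence, $v_j/\|v_j\wedge\delta\|$ converges modulo $\bR\delta$ to a vector $v_\infty\in\delta^\perp\setminus\bR\delta$.

\subsubsection{Generic pairs}
For $\delta_1,\delta_2\in\Delta$, put $\delta_0=\delta$, $\delta_3=T_{\delta_2}\delta_1$, $a_i=\ip{\delta_i,\delta}$, and
\[
\zeta=\ip{\delta_1,\delta_2}\delta_0+\ip{\delta_2,\delta_0}\delta_1+\ip{\delta_0,\delta_1}\delta_2 .
\]
Call the pair \emph{generic} if $\ip{\delta_i,\delta_j}\neq0$ for $0\leq i<j\leq3$, if $\ip{v_\infty,\zeta}\neq0$, and if the same holds with $\delta_1,\delta_2$ exchanged. This is a nonempty Zariski open condition, since $v_\infty$ and $\delta$ are linearly independent. For a generic pair $\zeta\neq0$, so $U=\operatorname{span}(\delta_0,\delta_1,\delta_2)$ has dimension $3$ and radical $\bR\zeta$.

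\subsubsection{The plane}
The linear forms on $U$ with value $1$ on $\zeta$ form an affine plane. Its affine functions are the elements of $U$, and $\{u,u'\}=\ip{u',u}$ defines an area form. For $v\in V$ with $\ip{v,\zeta}\neq0$, put
\[
\pi(v)=\ip{v,\cdot}\big/\ip{v,\zeta}.
\]
Then $\pi\circ T_{\delta_i}=S_{f_i}\circ\pi$, where $f_i=\delta_i$. On $\ell_0$ we have $f_i=-a_i(x-p_i)$ for $i\geq1$, and $p_1\neq p_2$ by linear independence. Since $f_3=f_1+\ip{\delta_1,\delta_2}f_2$, we get
\begin{equation}\label{eq:ratio}
\varrho=\frac{p_3-p_1}{p_2-p_1}=\frac{\ip{\delta_1,\delta_2}a_2}{a_1+\ip{\delta_1,\delta_2}a_2}\notin\{0,1\}.
\end{equation}
So the $f_i$ form a configuration. As $H$ is free, we can identify it with the subgroup of $\Gamma$ generated by the $T_{\delta_i}^M$. It fixes $\zeta$.

\begin{proposition}[Collisions]\label{prop:collision}
For a generic pair and large $M$, there is $v\in\Delta$ with $\ip{v,\zeta}\neq0$ and $\pi(v)\in\cN$ that is fixed by elements of $H$ of all three types.
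\end{proposition}

\begin{proof}
The height $M\ip{v_j,\delta}/\ip{v_j,\zeta}$ of $\pi(v_j)$ is nonzero and tends to $0$. By Theorem~\ref{thm:returns}(1), there is $v\in\Delta$ with $\pi(v)\in\cN$.

Fix $i$, and choose $\gamma_1\in F$ of type $i$ with $\pi(\gamma_1v)\in\cN$. Suppose $\gamma_k\cdots\gamma_1$ has been built, and consider its leftmost syllable that is not a power of $S$. For each of the two types different from the index of this syllable, choose $\gamma_{k+1}\in F$ of that type which brings the current point back to $\cN$. No syllable in $S_1,S_2,S_3$ is ever cancelled or merged. So at stage $k$ we have $2^{k-1}$ distinct elements, all of type $i$ and with the same offset.

For $\gamma\in F$, the vector $\gamma v'-v'$ is a linear function of $\ip{v',\cdot}|_U=\ip{v',\zeta}\pi(v')$. Hence it is bounded for $v'\in Hv$ with $\pi(v')\in\cN$. Our $2^{k-1}$ elements therefore send $v$ to vanishing cycles of norm $O(k)$.

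A discrete subgroup of $\Sp(V)$ has polynomially many elements in a norm ball, and $T_{\delta'}$ determines $\pm\delta'$. So there are only $k^{O(1)}$ vanishing cycles of norm $O(k)$. For large $k$, two of the elements agree on $v$, and Lemma~\ref{lem:basic}(4) concludes the proof.
\end{proof}

\subsection{The lattice}\label{ssec:lattice}

\begin{proposition}[Rational structure]\label{prop:Q}
There are a $\bQ$-structure on $V$ and a positive multiple $\omega$ of the symplectic form such that $\omega$ and all $T_{\delta'}$, $\delta'\in\Delta$, are defined over $\bQ$.
\end{proposition}

\begin{proof}
For a generic pair, Propositions~\ref{prop:collision} and~\ref{prop:rational} show that \eqref{eq:ratio} is rational. Put $u_i=\delta_i/a_i$. Then $a_2^2\ip{u_1,u_2}\in\bQ^\times$, and by symmetry $a_1^2\ip{u_1,u_2}\in\bQ^\times$. In particular $a_2^2/a_1^2\in\bQ$.

Choose a basis of $V$ made of pairwise generic vanishing cycles $\delta_1,\dots,\delta_{2n}$. Let $V_\bQ$ be the $\bQ$-span of the $u_i$, and let $\omega=a_1^2\ip{\cdot,\cdot}$, which is rational on $V_\bQ$. Let $\Delta'$ be the set of $\delta'\in\Delta$ that form a generic pair with every $\delta_i$. For such $\delta'$, put $a'=\ip{\delta',\delta}$ and $u'=\delta'/a'$. All $\omega(u',u_i)$ are rational, so $u'\in V_\bQ$, and
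\[
T_{\delta'}=1+(a'^2/a_1^2)\,\omega(\cdot,u')\,u'
\]
is rational.

For $\gamma\in\Gamma$, the set $\Delta'\cap\gamma^{-1}\Delta'$ is Zariski dense in $V$. The corresponding elements $T_{\delta'}-1$ thus span the Lie algebra, and conjugation by $\gamma$ keeps them rational. So $\Gamma$ preserves the rational structure of the Lie algebra. Every $T_{\delta'}$ is $\Gamma$-conjugate to a rational one, and hence is rational.
\end{proof}

We finish with the criterion of Singh--Venkataramana \cite[Thm.~1.2]{SV}, in the form of Bajpai--Dona--Nitsche \cite[Lemma~1]{BDNa}. Let $L$ be a lattice of rank at least $4$ with a nondegenerate integral symplectic form. A Zariski dense subgroup of $\Sp(L)$ has finite index if it contains two transvections whose directions are linearly independent and orthogonal.

\begin{theorem}[Arithmeticity]\label{thm:arith}
A discrete Zariski dense subgroup of $\Sp(V)$ that contains $T_\delta$ and violates \eqref{eq:UT} is commensurable with a conjugate of $\Sp_{2n}(\bZ)$.
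\end{theorem}

\begin{proof}
Choose a lattice $L\subset V_\bQ$ on which $\omega$ is integral. The group $\Gamma_L=\Gamma\cap\Sp(L)$ contains a power of every $T_{\delta'}$, so it is Zariski dense. Apply Proposition~\ref{prop:collision} with $M$ divisible enough that $H\subset\Gamma_L$. We obtain $\sigma\in\Gamma_L$ of infinite order that fixes a vanishing cycle $v$ and a vector $\zeta$ with $\ip{v,\zeta}\neq0$.

The vectors $e$ with $\sigma^je\in e+\bR v$ for some $j\geq1$ form a subspace. It is proper. Otherwise a power of $\sigma$ would be a transvection along $v$, and it would be trivial because it fixes $\zeta$.

Choose $v_0\in L\cap\bR v$ and a nonzero integer $m$ such that $T'=1+m\,\omega(\cdot,v_0)v_0$ lies in $\Gamma_L$. Choose $e\in L$ on the line of a vanishing cycle, outside the subspace above, with $c=\omega(e,v_0)\neq0$. Take $j\geq1$ with $\sigma^j\equiv1$ mod $mc^2$, and write $\sigma^je=e+mc^2w$ with $w\in L$. Since $\omega(\sigma^je,v_0)=c$, we have
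\[
\omega(T'^k\sigma^je,\,e)=mc^2\big(\omega(w,e)-k\big).
\]
For $k=\omega(w,e)$, the vector $e'=T'^k\sigma^je$ is orthogonal to $e$. We have $e'\neq e$ by the choice of $e$, and both pair to $c$ with $v_0$, so they are linearly independent.

Both are directions of transvections in $\Gamma_L$. So $\Gamma_L$ has finite index in $\Sp(L)$. As a lattice, it also has finite index in the discrete group $\Gamma$.
\end{proof}

\section{Uniformly transverse groups}\label{sec:transverse}

\paragraph{Outline of section}
We prove Theorem~\ref{thm:criteria} in \S\ref{ssec:criteria} and Theorem~\ref{thm:curves} in \S\ref{ssec:curves}.

\subsection{Centralizers and normal closures}\label{ssec:criteria}

\subsubsection{Setup}\label{sssec:height}
Let $\Gamma$ be discrete and uniformly transverse. Represent each point of $\Lambda\setminus\{[\delta]\}$ by the vector $u$ with $\ip{u,\delta}=1$. Write $u=t(u)\delta+b(u)$, with $b(u)$ in a fixed complement of $\bR\delta$. By \eqref{eq:UT}, $b(u)$ is bounded. Therefore
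\begin{equation}\label{eq:height}
\ip{u,u'}=t(u')-t(u)+O(1),\qquad t(Tu)=t(u)+1 .
\end{equation}

By discreteness, bounded subsets of $\Delta$ are finite and $\Delta\cap\bR\delta=\{\pm\delta\}$. So, by \eqref{eq:UT}, the vanishing cycles with $|\ip{\delta',\delta}|\leq A$ form finitely many $T$-orbits, for each $A$. In particular, the pairings of non-proportional vanishing cycles are bounded away from $0$.

\subsubsection{Spinning families}
We use a theorem of Clay--Mangahas--Margalit \cite[Thm.~1.6]{CMM}, in the following special case of \cite[Thm.~1.3]{BDDKPS}. Let a group act on a set $\mathcal Y$, and let $d_X$ be an invariant family of metrics on the sets $\mathcal Y\setminus\{X\}$. Assume that for some $\theta$:
\begin{itemize}
\item $d_X(Y,Z)>\theta$ implies $d_Y(X,Z)\leq\theta$;
\item for given $Y,Z$, only finitely many $X$ have $d_X(Y,Z)>\theta$.
\end{itemize}
Let $G_X$ be an equivariant family of subgroups, with $G_X$ fixing $X$. If $d_X(Y,gY)$ exceeds a constant depending on these data, for all $Y\neq X$ and all $g\in G_X\setminus\{1\}$, then the $G_X$ generate a free product of some of them.

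\begin{proof}[Proof of Theorem~\ref{thm:criteria}]
Conditions (2)--(5) hold for groups commensurable with $\Sp_{2n}(\bZ)$. For (5), the normal closure has finite index by Margulis's normal subgroup theorem, so it contains $\bZ^2$. By Theorem~\ref{thm:main}, it remains to show that (2)--(5) all fail if $\Gamma$ is uniformly transverse.

A projective line in $\Lambda$ would meet each $\delta'^\perp$, and so would contain each $[\delta']$. This contradicts Zariski density, so (2) and (3) fail.

The centralizer of $T$ preserves $\pm\delta$. By \S\ref{sssec:height}, a subgroup of finite index fixes the $T$-orbit of each member of a basis of vanishing cycles. This subgroup acts trivially on $V/\bR\delta$. It is thus a discrete group of transvections along $\delta$, and is cyclic. So (4) fails.

For (5), take $\mathcal Y=\Delta/\pm1$, and for distinct points set
\[
d_{\delta_0}(\delta_1,\delta_2)=\left|\frac{\ip{\delta_1,\delta_2}}{\ip{\delta_1,\delta_0}\ip{\delta_2,\delta_0}}\right|+A .
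\]
By \eqref{eq:height} this is a metric for a large constant $A$. The fractions in $d_{\delta_0}(\delta_1,\delta_2)$ and $d_{\delta_1}(\delta_0,\delta_2)$ have product $\ip{\delta_0,\delta_1}^{-2}$, which is bounded. This gives the first axiom. If $d_{\delta_0}(\delta_1,\delta_2)>A+1$, then $\delta_0$ has bounded pairing with $\delta_1$ and with $\delta_2$. It is then bounded modulo each of these two lines, hence bounded, which gives the second axiom.

Finally, $d_\delta(\delta_1,T^j\delta_1)=|j|+A$ for $j\neq0$. So for large $k$, the conjugates of $T^k$ generate a free product of infinite cyclic groups.
\end{proof}

\subsection{Connected limit sets}\label{ssec:curves}

\begin{proof}[Proof of Theorem~\ref{thm:curves}(1)]
Let $Y=\Lambda\setminus\{[\delta]\}$, normalized as in \S\ref{sssec:height}. By homogeneity, it suffices to show that the relation $\ip{u,u'}>0$ is transitive on the vanishing cycles in $Y$.

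As $\Lambda$ is compact and connected, any component $K$ of $Y$ accumulates at $[\delta]$. So $t(K)$ contains a half-line, say $[t_0,\infty)$. Let $u\in Y$ be a vanishing cycle. By \eqref{eq:height}, the function $\ip{u,\cdot}$ changes sign on $T^{-j}K$ for all large $j$. Its only zero on $Y$ is $u$, so $u\in T^{-j}K$. Thus all vanishing cycles lie in one component, and $Y$ is connected.

The point $u$ separates $Y$ into the two open sets where $\ip{u,\cdot}$ is positive or negative. Hence $Y_u=\{u'\in Y:\ip{u,u'}\geq0\}$ is connected. If $\ip{u_1,u_2}>0$, then $Y_{u_2}$ does not contain $u_1$. So $\ip{u_1,\cdot}$ has no zero on $Y_{u_2}$, and is positive on all of it.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:curves}(2)]
The group $\Gamma_N$ is Zariski dense \cite{BH,FF}. Let $\Gamma\supset\Gamma_N$ be discrete. Suppose first that $\Gamma$ is commensurable with $\Sp(L)$ for a lattice $L$. Its unipotent elements are then rational, and $\Gamma_N$ is generated by two of them. So the monodromy at infinity has a rational characteristic polynomial. This happens only for $N=4,5$. By Theorem~\ref{thm:main}, $\Gamma$ is therefore uniformly transverse.

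Filip \cite[Thm.~2]{Filip} constructs a continuous $\Gamma_N$-equivariant map $\xi\colon\partial\mathbb H^2\to\bP(V)$ such that distinct points have non-orthogonal images. Its image $\Lambda_N$ is a circle on which $\Gamma_N$ acts minimally, so it is the limit set of $\Gamma_N$.

This circle meets every hyperplane. Otherwise it would lift to $V$, and the pairing would be a nonvanishing antisymmetric function on the connected space of pairs of distinct points. So each vanishing cycle $\delta'$ of $\Gamma$ lies on $\Lambda_N$, because $\delta'^\perp$ meets $\Lambda$ only at $[\delta']$. Thus $\Lambda=\Lambda_N$.

Let $\gamma_j\in\Gamma$ be distinct. Pass to a subsequence along which $\gamma_j/\|\gamma_j\|$ converges to some $X$. The image of $X$ is isotropic and is spanned by points of $\Lambda$, so it is a single point $\lambda^+\in\Lambda$. The same argument for $\gamma_j^{-1}$ shows that $\ker X=(\lambda^-)^\perp$ for some $\lambda^-\in\Lambda$. So $\gamma_j\to\lambda^+$ locally uniformly on $\Lambda\setminus\{\lambda^-\}$.

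Hence $\Gamma$ acts on the circle $\Lambda$ as a convergence group. By Tukia, Gabai and Casson--Jungreis \cite{Tukia,Gabai,CJ}, such an action is conjugate to that of a Fuchsian group, up to a finite kernel and index two. The subgroup $\Gamma_N$ is finitely generated and acts minimally, so it has finite covolume in $\mathbb H^2$. It therefore has finite index in $\Gamma$.
\end{proof}

\end{document}
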